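# The singular limits of the sinh-Poisson equation and the Grossi–Pistoia conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limits as λ→0 of bounded-mass solutions of $-\Delta u=\lambda(e^u-e^{-u})$ in a planar domain with Dirichlet conditions. At a blow-up point of order $k$, the derivatives $\partial_z,\partial_z^3,\dots,\partial_z^{2|k|-1}$ of the regular part of the limit must vanish. Conversely, every configuration satisfying these conditions is a limit of solutions in $O(\lambda)$-perturbations of the domain. If it is nondegenerate, it is the limit of a unique family of solutions in the domain itself. This disproves the conjecture of Grossi and Pistoia that bubble towers exist in every domain: one-point blow-up of all orders occurs only in centrally symmetric domains. In a generic domain all blow-up is simple, and we describe all solutions of bounded mass for small λ.

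## 1. Introduction

Let $\Omega\subset\mathbb C$ be a smooth bounded domain, with Green function $G(z,\xi)=-\frac1{2\pi}\log|z-\xi|+H(z,\xi)$ and Robin function $H(\xi,\xi)$. We study

$$-\Delta u=\lambda(e^u-e^{-u})\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\tag{1.1}$$

as $\lambda\downarrow0$. The *mass* of a solution is $\lambda\int_\Omega(e^u+e^{-u})$.

A *configuration* is a function

$$U=8\pi\sum_{i=1}^Nk_iG(\cdot,\xi_i),\qquad k_i\in\mathbb Z\setminus\{0\},$$

where $S=\{\xi_1,\dots,\xi_N\}$ consists of $N\ge0$ distinct points of Ω. Its regular part at $\xi_i$ is $h_i=U+4k_i\log|z-\xi_i|$. We say that solutions $u_n$, with $\lambda_n\to0$, *converge to $U$* if

$$u_n\to U\ \text{ in }C^1_{\rm loc}(\overline\Omega\setminus S),\qquad\lambda_ne^{\pm u_n}\rightharpoonup\sum_i4\pi k_i(k_i\pm1)\,\delta_{\xi_i}.$$

The point $\xi_i$ is *simple* if $|k_i|=1$ and *multiple* otherwise. For $k\ge1$, we say that Ω *carries order $k$* (at ξ) if some sequence of solutions converges to $8\pi kG(\cdot,\xi)$.

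### Previous results

Every sequence of solutions with bounded mass and $\lambda_n\to0$ has a subsequence converging to a configuration. This follows from work of Ohtsuka–Suzuki [OS] and Jost–Wang–Ye–Zhou [JWYZ]; see also [JWY], and [AJY] for the boundary. The classical Pohozaev condition on the location of the points is $\nabla h_i(\xi_i)=0$. It says that $(\xi_i)$ is a critical point of the Kirchhoff–Routh function

$$\mathcal H_k(\xi)=\sum_ik_i^2H(\xi_i,\xi_i)+\sum_{i\ne j}k_ik_jG(\xi_i,\xi_j).$$

When all points are simple, stable critical points give solutions [BP, BPW]. For generic domains $\mathcal H_k$ is a Morse function [BMP].

Whether multiple points occur was asked in [JWYZ]. Esposito and Wei [EW] found an example for a Neumann problem in the disc. Grossi and Pistoia [GP, Theorem 1.1] constructed bubble towers and proved:

> If $0\in\Omega=-\Omega$, then Ω carries every order $k$ at $0$.

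They conjectured that the symmetry is unnecessary: "in any domain Ω it is possible to construct a family of sign-changing solutions which blows-up at the maximum point of the Robin's function with the prescribed blow-up values."

Pistoia and Ricciardi [PR] extended the construction to unequal exponents, again under symmetry. Figueroa [F] avoided symmetry by removing a shrinking disc around the blow-up point. To my knowledge, for fixed domains there has been neither an existence result without symmetry nor any obstruction beyond the Pohozaev condition.

### New results

Call a configuration **balanced** if

$$\partial_z^{\,2j-1}h_i(\xi_i)=0\qquad\text{for }j=1,\dots,|k_i|\text{ and }i=1,\dots,N.\tag{1.2}$$

The conditions with $j\ge2$ are new. They make the equations for the points $\xi_i$ overdetermined as soon as one point is multiple.

**Theorem A.** *Every sequence of solutions of (1.1) with $\lambda_n\to0$ and bounded mass has a subsequence converging to a balanced configuration.*

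Section 5 defines *nondegeneracy* of a balanced configuration as invertibility of an explicit real square matrix of size $2\sum|k_i|$. When all points are simple, it means that the Hessian of $\mathcal H_k$ is invertible.

**Theorem B.** *Let $U\ne0$ be a balanced configuration in Ω.*

1. *For all small $\lambda>0$ there are a domain $\Omega_\lambda=(\mathrm{id}+\theta_\lambda)\Omega$ and a solution $u_\lambda$ of (1.1) in $\Omega_\lambda$ such that $u_\lambda\circ(\mathrm{id}+\theta_\lambda)$ converges to $U$. Here $\theta_\lambda$ is supported near $\partial\Omega$ and is $O(\lambda)$ in every $C^m$ norm.*
2. *If $U$ is nondegenerate, one can take $\Omega_\lambda=\Omega$. Moreover, any solutions $u_n$ in Ω converging to $U$ satisfy $u_n=u_{\lambda_n}$ for large $n$.*

The next theorem settles the conjecture.

**Theorem C.**

1. *Ω carries infinitely many orders if and only if it is centrally symmetric about one of its points.*
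2. *Let $\Omega=F(\mathbb D)$, where $F(w)=w+\sum_{n\ge2}a_nw^n$ is conformal on the unit disc. If Ω carries order $k$ at $0$, then*
$$a_2=a_4=\dots=a_{2k}=0.\tag{1.3}$$
*Conversely, (1.3) is sufficient if $\mathcal D_k(a_3,\dots,a_{4k-1})\ne0$. Here $\mathcal D_k$ is a universal polynomial in the real and imaginary parts of the coefficients, with $\mathcal D_k(0)\ne0$.*
3. *Suppose in addition that Ω is convex and $0$ is the maximum point of its Robin function. Then Ω carries order $2$ if and only if $a_4=0$.*
4. *For $m\ge1$ and small $a\ne0$, the convex domain given by $F(w)=w+aw^{2m+2}$ carries exactly the orders $1,\dots,m$.*

The normalization of $F$ is harmless, since a similarity only rescales λ. Taking $m=1$ in part 4 gives analytic convex domains, arbitrarily close to a disc, in which the conjecture fails for every $k\ge2$.

For the last result, fix a smooth bounded domain $\Omega_0$. Let Θ be the set of $\theta\in C^\infty(\overline\Omega_0;\mathbb R^2)$ for which $\mathrm{id}+\theta$ is an embedding. It is an open subset of a Fréchet space, hence a Baire space.

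**Theorem D.** *For θ in a residual subset of Θ, the domain $\Omega=(\mathrm{id}+\theta)\Omega_0$ has the following properties.*

1. *Every blow-up point of every bounded-mass sequence with $\lambda_n\to0$ is simple.*
2. *Let $M>0$ with $M\notin8\pi\mathbb N$. There are finitely many configurations with $1\le N<M/8\pi$, all $k_i=\pm1$, and $\nabla\mathcal H_k(\xi)=0$. For small λ, the nonzero solutions of mass at most $M$ are exactly the solutions $u_\lambda$ of Theorem B(2), one for each such configuration.*

These results concern constant coefficients and equal exponents. We do not decide which degenerate balanced configurations are attained in the unperturbed domain.

### Method

The first new condition can be checked by hand. Solutions satisfy

$$\partial_{\bar z}\big(u_{zz}^2+\tfrac14u_z^4\big)=-\tfrac\lambda4\,\partial_z\big(u_z^2(e^u+e^{-u})\big).$$

By Stokes' theorem, $U_{zz}^2+\frac14U_z^4$ has zero residue at $\xi_i$. Given $\nabla h_i(\xi_i)=0$, this residue equals $4k_i(1-k_i^2)\,\partial_z^3h_i(\xi_i)$.

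To obtain all the conditions, we let the Lax pair of the equation degenerate to a Schrödinger equation with trivial monodromy. We then apply the criterion of Duistermaat and Grünbaum [DG], whose proof is included. Related monodromy conditions appear in Dorfmeister and Haak's work on constant mean curvature surfaces [DH], and a related degeneration appears in [CKS]. For other equations, compare the vanishing theorems in [WZ] and the use of conserved quantities to determine Toda masses in [N].

For the converse we use the classical Bianchi–Bäcklund transformation (see [SW]), in a scaling in which it adds or removes one level of a tower exactly. Matching Cauchy data, as in [BaP], then becomes a regular perturbation problem at $\lambda=0$.

## 2. Compactness

This section is standard, and we include the short proofs. Consider

$$-\Delta u_n=\lambda_nW(e^{u_n}-e^{-u_n}),\qquad\lambda_n\downarrow0,\tag{2.1}$$

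in a disc $D$ centred at $0$, with $W$ positive and Lipschitz on $\overline D$. Masses now include the weight $W$.

The Brezis–Merle inequality [BM, Theorem 1] bounds $\int_De^{3|w|/2}$ when $w|_{\partial D}=0$ and $\|\Delta w\|_{L^1}\le2\pi$. Split $u_n$ into such a function and a harmonic function. Elliptic estimates then give:

**(BM)** If the masses are at most $2\pi$ and $u_n$ is bounded in $L^1(D)$, then $u_n$ is locally uniformly bounded.

**Lemma 2.1.** *Suppose $u_n\to U=-4k\log|z|+h$ in $C^1_{\rm loc}(\overline D\setminus\{0\})$, with $k\in\mathbb R$ and $h$ harmonic in $D$. Then $\lambda_nWe^{\pm u_n}\rightharpoonup4\pi k(k\pm1)\delta_0$. If $k=0$, then $u_n\to h$ in $C^1(\overline D)$.*

*Proof.* Both densities tend to zero away from $0$. The Pohozaev identity reads

$$\lambda_n\int_{B_r}\operatorname{div}(Wx)(e^{u_n}+e^{-u_n})=r\int_{\partial B_r}\Big[\tfrac12\big((\partial_\nu u_n)^2-(\partial_\tau u_n)^2\big)+\lambda_nW(e^{u_n}+e^{-u_n})\Big].$$

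On $B_r$ we have $\operatorname{div}(Wx)=(2+O(r))W$. Letting $n\to\infty$ and then $r\to0$ shows that the sum of the two masses tends to $8\pi k^2$. Their difference tends to $8\pi k$ by the divergence theorem.

If $k=0$, then (BM) applies. The right side of (2.1) therefore tends to zero uniformly, which gives the last claim. ∎

Now let $u_n$ be as in Theorem A. It is bounded in $W_0^{1,q}$ for $q<2$. Pass to a subsequence along which $u_n$ and the mass measures converge weakly.

Near a boundary point, flatten $\partial\Omega$ conformally and extend $u_n$ by odd reflection. This gives an equation of the form (2.1). By (BM), $u_n$ converges in $C^1_{\rm loc}$, outside a finite subset of $\overline\Omega$, to a harmonic function $U$.

Since $\Delta U$ is a measure, $U=-4k\log|z-\xi|+\text{harmonic}$ near each exceptional point ξ. At a boundary point this holds after reflection, and oddness forces $k=0$. Lemma 2.1 removes all points with $k=0$ and gives the masses at the others.

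Thus $u_n$ converges to $U=8\pi\sum k_iG(\cdot,\xi_i)$, with $\xi_i\in\Omega$ and, so far, real $k_i\ne0$.

## 3. The obstruction

Theorem A follows by applying the next proposition to $\operatorname{sgn}(k_i)u_n$ near $\xi_i$. We allow $\beta\ne0$, which corresponds to residual mass in the mean field form of the equation.

**Proposition 3.1.** *Let $u_n$ be smooth solutions of $-\Delta u_n=\alpha_ne^{u_n}-\beta_ne^{-u_n}$ in $D$, with constants $\alpha_n\to0$ and $\beta_n\to\beta$. Suppose*

$$u_n\to U=-4k\log|z|+h\quad\text{in }C^1_{\rm loc}(D\setminus\{0\}),$$

*where $k>0$ and $h\in C^\infty(D)$. Then $k$ is an integer, and $\partial_z^{2j-1}h(0)=0$ for $j=1,\dots,k$.*

*Proof.* **Step 1: trivial monodromy.** For $\mu\in\mathbb C\setminus\{0\}$, the compatibility condition of

$$\psi_z=\begin{pmatrix}u_z/2&\mu\\ \mu&-u_z/2\end{pmatrix}\psi,\qquad\psi_{\bar z}=-\frac1{8\mu}\begin{pmatrix}0&\alpha e^u\\ \beta e^{-u}&0\end{pmatrix}\psi\tag{3.1}$$

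is $-\Delta u=\alpha e^u-\beta e^{-u}$. So each $u_n$ has a fundamental matrix defined on all of $D$. Normalize it to be the identity at a fixed point other than $0$.

By continuous dependence along paths, these matrices converge on $D\setminus\{0\}$ to a *single-valued* fundamental matrix of the limit system. It has determinant $1$.

In the limit $\alpha=0$, so the two entries of the first row are holomorphic. They have Wronskian μ and solve

$$\phi''=(q+\mu^2)\phi,\qquad q=p_z+p^2,\quad p=U_z/2.\tag{3.2}$$

In particular $q$ is holomorphic in $D\setminus\{0\}$. Since $z^2q$ is smooth at $0$,

$$q=\frac{k(k+1)}{z^2}+\sum_{j\ge-1}q_jz^j.$$

Put $p_j=\partial_z^{j+1}h(0)/(2\,j!)$. Comparing $z$-derivatives of $z^2q$ at $0$ gives

$$q_{j-1}=(j-2k)p_j+\sum_{i+l=j-1}p_ip_l\qquad(j\ge0).\tag{3.3}$$

The origin is a regular singular point of (3.2), with exponents $k+1$ and $-k$. All solutions are single-valued, hence meromorphic. Therefore $k$ is an integer, and for each $\mu\neq0$ there is a solution $\sum_{n\ge0}s_nz^{n-k}$ with $s_0=1$.

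**Step 2: $q_{-1}=q_1=\dots=q_{2k-1}=0$.** With $s_n=0$ for $n<0$, the coefficients satisfy

$$n(n-2k-1)s_n=R_n:=\mu^2s_{n-2}+\sum_{j\ge-1}q_js_{n-2-j}.$$

This determines $s_1,\dots,s_{2k}$ as polynomials in $\mu^2$. It also forces the polynomial $R_{2k+1}$ to vanish identically.

Suppose $q_{2l-1}\ne0$, with $l\in\{0,\dots,k\}$ minimal. Then $s_n=0$ for odd $n<2l+1$. Induction on the index, up to $2k+1$, shows the following for degrees in $\mu^2$:

- $s_{2j}$ has degree $j$, and its leading coefficient has sign $(-1)^j$.
- $R_{2l+1+2j}$ has degree $j$, and its leading coefficient is a positive multiple of $(-1)^jq_{2l-1}$.

Indeed, $n(n-2k-1)<0$ for $1\le n\le2k$. The only term of top degree in $R_{2j}$ is $\mu^2s_{2j-2}$. The terms of top degree in $R_{2l+1+2j}$ are $q_{2l-1}s_{2j}$ and, if $j\ge1$, $\mu^2s_{2l-1+2j}$. Both have leading coefficients of the stated form.

Taking $j=k-l$ contradicts $R_{2k+1}\equiv0$.

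**Step 3.** Use (3.3) successively for $j=0,2,\dots,2k-2$. Each product $p_ip_l$ contains a factor with even index less than $j$. Hence $p_0=p_2=\dots=p_{2k-2}=0$. ∎

## 4. Adding and removing a level of a tower

Put $\kappa=\lambda/8$, so that the equation becomes

$$u_{z\bar z}+2\kappa(e^u-e^{-u})=0.\tag{4.1}$$

Let $D=\{|z|<r\}$, with base point $z_0=r$. A *solution on $\overline D$* means a solution in $C^\infty(D)\cap C^1(\overline D)$.

Let ψ be a nonzero solution of (3.1) with $\mu=1$ and $\alpha=\beta=8\kappa$. Set $E=e^{u/2}$, $y=\psi_1/\psi_2$ and $Y=y/E$. Then

$$Y_z=\tfrac12u_zY+E^{-1}-EY^2,\qquad Y_{\bar z}=-\tfrac12u_{\bar z}Y-\kappa(E-E^{-1}Y^2).\tag{4.2}$$

Thus, for a solution $u$ on $\overline D$ and $\gamma\in\mathbb C\setminus\{0\}$, the system (4.2) has a unique solution $Y:\overline D\to\mathbb C\cup\{\infty\}$ with $Y(z_0)=\gamma$. Define

$$T_{\kappa,\gamma}u=\hat u:=u+2\log\frac{|Y|^2+\kappa}{1+\kappa|Y|^2}.\tag{4.3}$$

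**Lemma 4.1.** *For $\kappa>0$, $\hat u$ is a solution on $\overline D$, the pair $(\hat u,-1/\overline Y)$ satisfies (4.2), and $T_{\kappa,-1/\bar\gamma}\hat u=u$.*

*Proof.* The logarithm in (4.3) is a smooth function on the Riemann sphere, so $\hat u$ has the required regularity. The set where $Y\in\{0,\infty\}$ is nowhere dense, because $\partial_z\psi_j\neq0$ wherever $\psi_j=0$. By continuity it suffices to compute outside this set.

Put $s=|Y|^2$, $A=1+\kappa s$ and $B=s+\kappa$, so that $\hat E=EB/A$. From (4.2) we get $s_z=A\overline Y/E-BEY$. Hence

$$\tfrac12\hat u_z=\tfrac12u_z+(1-\kappa^2)\Big(\frac{\overline Y}{EB}-\frac{EY}A\Big).\tag{4.4}$$

For $\hat Y=-1/\overline Y$, conjugating (4.2) gives

$$\hat Y_z=\tfrac12u_z\hat Y+\kappa E^{-1}-\kappa E\hat Y^2,\qquad\hat Y_{\bar z}=-\tfrac12u_{\bar z}\hat Y-E+E^{-1}\hat Y^2.$$

Substitute (4.4), using

$$\overline Y\hat Y=-1,\qquad Y\hat Y=-s\hat Y^2,\qquad A-\kappa B=1-\kappa^2,\qquad B-\kappa A=(1-\kappa^2)s.$$

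The result is (4.2) for $(\hat u,\hat Y)$. Cross-differentiating that system gives

$$\hat Y\big(\hat u_{z\bar z}+2\kappa(e^{\hat u}-e^{-\hat u})\big)=0,$$

so $\hat u$ is a solution. Finally, replacing $s$ by $1/s$ inverts $B/A$, which proves the last claim. ∎

At $\kappa=0$ the same computation is valid wherever $Y\ne0,\infty$. In that case $y$ is holomorphic, and

$$y'=u_zy+1-y^2,\qquad\hat u=4\log|y|-u,\qquad\hat y=-y.\tag{4.5}$$

Let $\mathcal E_j$ be the algebra of holomorphic germs $e$ at $0$ with $e(-z)=e(z)+O(z^{2j+1})$. Equivalently, the coefficients of $z,z^3,\dots,z^{2j-1}$ vanish. A holomorphic function of an element of $\mathcal E_j$ lies in $\mathcal E_j$.

Say that a germ $U$ has *level $j$* if $U=\pm4j\log|z|+\operatorname{Re}e$ with $e\in\mathcal E_j$. Condition (1.2) says that $U$ has level $|k_i|$ at $\xi_i$. Level $0$ means harmonic across $0$.

**Lemma 4.2.** *If $U$ has level $j\ge1$, then $y'=U_zy+1-y^2$ has a meromorphic solution near $0$ such that:*

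- *$4\log|y|-U$ has level $j-1$;*
- *$z(y+1/y)$ belongs to $\mathcal E_j$ and equals $1-2j$ at $0$.*

*Proof.* By the symmetry $(U,y)\mapsto(-U,1/y)$, we may assume

$$U_z=-2j/z+\sum_{n\ge0}d_nz^n,\qquad d_0=d_2=\dots=d_{2j-2}=0.$$

We seek $\eta=1/y=\sum_{n\ge1}\eta_nz^n$, and put $\eta_0=0$. The equation $\eta'=-U_z\eta+1-\eta^2$ becomes

$$(n-2j)\eta_n=\delta_{n1}-\sum_{i+l=n-1}(d_i+\eta_i)\eta_l.$$

For even $n\le2j$, one of $i,l$ is even, so the right side vanishes by induction. The resonant equation $n=2j$ is therefore solvable, and we choose $\eta_{2j}=0$.

The resulting series converges. Indeed, put $\psi_1=z^{-j}\exp\int_0^z(\frac12\sum d_nz^n+\eta)$ and $\psi_2=\eta\psi_1$. This is a formal Laurent solution of the first system in (3.1) with $\mu=1$. That system has a simple pole, so its formal solutions converge.

Thus $\eta/z\in\mathcal E_j$, with value $1/(1-2j)$ at $0$. Both assertions follow. ∎

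Let $U$ have level $K\ge1$. Iterating Lemma 4.2 gives germs $U^K=U,\dots,U^0$ and $y_K,\dots,y_1$, with

$$U^{j-1}=4\log|y_j|-U^j.$$

Fix $D$ so small that $U^0$ is harmonic near $\overline D$ and no $y_j$ has a zero or pole in $\overline D\setminus\{0\}$. Put $\gamma_j=(e^{-U^j/2}y_j)(z_0)$. For $\kappa>0$ define

$$\mathsf{Down}_\kappa=T_{\kappa,\gamma_1}\circ\dots\circ T_{\kappa,\gamma_K},\qquad\mathsf{Up}_\kappa=T_{\kappa,-1/\bar\gamma_K}\circ\dots\circ T_{\kappa,-1/\bar\gamma_1}.$$

By Lemma 4.1, these are mutually inverse bijections of the set of solutions on $\overline D$.

Apply continuous dependence to (4.2) along paths in $\overline D\setminus\{0\}$, and use (4.3)–(4.5). For solutions on $\overline D$ with $\kappa_n\downarrow0$, this gives

$$u_n\to U\ \Longrightarrow\ \mathsf{Down}_{\kappa_n}u_n\to U^0,\qquad w_n\to U^0\ \Longrightarrow\ \mathsf{Up}_{\kappa_n}w_n\to U,\tag{4.6}$$

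where all convergences are in $C^1_{\rm loc}(\overline D\setminus\{0\})$.

## 5. Nondegeneracy and a chart for the local solutions

Let $U$ be balanced. Translate $\xi_i$ to $0$ and put $K=|k_i|$. Choose $f\in z^{-2K}\mathcal E_K$ with $\log|f|^2=\operatorname{sgn}(k_i)U$. Define $X_0,\dots,X_{2K-1}$ by

$$X_0=1,\qquad X_{2j+1}'=fX_{2j},\qquad X_{2j+2}'=X_{2j+1}/f,\tag{5.1}$$

taking primitives with zero constant term. Inductively, $X_{2j}\in z^{2j}\mathcal E_K$ and $X_{2j+1}\in z^{2j+1-2K}\mathcal E_K$, and no integrand has a residue. Set

$$P_m=P_m^{(i)}=\sum_{a+b=m}X_{2a}X_{2b+1},\qquad0\le m<K.$$

Let $\mathcal V$ be the space of real harmonic functions $v$ in $\Omega\setminus S$ that vanish on $\partial\Omega$ and satisfy

$$v=\operatorname{Re}\sum_{j=1}^{|k_i|}c_{ij}(z-\xi_i)^{1-2j}+\text{harmonic}\quad\text{near each }\xi_i.\tag{5.2}$$

Its real dimension is $2\sum|k_i|$.

**Definition.** $U$ is *nondegenerate* if $v=0$ is the only element of $\mathcal V$ satisfying

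$$\operatorname{Res}_{\xi_i}\big(v_zP^{(i)}_m\big)=0\qquad(0\le m<|k_i|,\ 1\le i\le N).\tag{5.3}$$

Return to the disc $D$ of Section 4. The *Cauchy data* of $u$ are $(u,r\partial_ru)|_{\partial D}$, considered in $\mathcal C=H^2(\partial D)\times H^1(\partial D)$. Let Λ be the multiplier $e^{in\theta}\mapsto|n|e^{in\theta}$.

**Proposition 5.1.** *There is a real-analytic map Φ from a ball about $0$ in $\mathbb R\times H^2(\partial D)$ to $\mathcal C$, with $\Phi(0,0)$ equal to the Cauchy data of $U$, that has the following properties.*

**(a)** *For $\kappa>0$, $\Phi(\kappa,g)$ is the Cauchy data of a solution $u^{\kappa,g}$ on $\overline D$. As $(\kappa,g)\to0$, we have $u^{\kappa,g}\to U$ in $C^1_{\rm loc}(\overline D\setminus\{0\})$.*

**(b)** *Suppose $\kappa_n\downarrow0$ and solutions $u_n$ on $\overline D$ tend to $U$ in $C^1_{\rm loc}(\overline D\setminus\{0\})$, with Cauchy data converging in $\mathcal C$. Then $u_n=u^{\kappa_n,g_n}$ for large $n$, with $g_n\to0$.*

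**(c)** *$L=\partial_g\Phi(0,0)$ is injective and differs from $g\mapsto(g,\Lambda g)$ by a compact operator.*

**(d)** *Each $Lg$ is the Cauchy data of a harmonic function in $D\setminus\{0\}$ satisfying (5.2) and (5.3) at $0$.*

*Proof.* **Construction and (a).** The analytic implicit function theorem gives a solution $w^{\kappa,g}\in H^{5/2}(D)\subset C^1(\overline D)$ of (4.1), close to $U^0$, with boundary values $U^0+g$. It is analytic in $(\kappa,g)$ near $0$. For $\kappa>0$ put $u^{\kappa,g}=\mathsf{Up}_\kappa w^{\kappa,g}$. The convergence in (a) follows from (4.6).

Each transformation can be computed from the Cauchy data $(a,b)$ alone. Along $z=re^{i\theta}$, with $E=e^{a/2}$, system (4.2) gives

$$\frac{dY}{d\theta}=\frac i2bY+iz(E^{-1}-EY^2)+i\kappa\bar z(E-E^{-1}Y^2),\tag{5.4}$$

with $Y$ prescribed at $\theta=0$. Then (4.3) and (4.4) give the new data $(\hat a,\hat b)$.

Regard this as a map on $\widetilde{\mathcal C}=H^2(0,2\pi)\times H^1(0,2\pi)$, with no periodicity required. It is analytic in $(\kappa,a,b)$ near $\kappa=0$ and the data of the relevant $U^j$. This follows from the implicit function theorem for (5.4), since the reference solution avoids $0$ and $\infty$.

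Composing these maps defines an analytic Φ with values in $\widetilde{\mathcal C}$. For $\kappa>0$ its values lie in the closed subspace $\mathcal C$. By the identity theorem they do so on the whole ball.

**(b)** Put $w_n=\mathsf{Down}_{\kappa_n}u_n$. By (4.6) and the case $k=0$ of Lemma 2.1, $w_n\to U^0$ uniformly on $\overline D$. By continuity of the maps on Cauchy data, $g_n=(w_n-U^0)|_{\partial D}\to0$ in $H^2$.

The difference $d=w_n-w^{\kappa_n,g_n}$ vanishes on $\partial D$ and satisfies $|\Delta d|\le C\kappa_n|d|$. Poincaré's inequality gives $d=0$ for large $n$. Now apply $\mathsf{Up}_{\kappa_n}$.

**(c)** The downward map on Cauchy data sends $\Phi(\kappa,g)$ to the data of $w^{\kappa,g}$. This holds for $\kappa>0$, hence for $\kappa=0$. Differentiating in $g$ shows that $L$ is injective.

At $\kappa=0$ we have $\hat a-a=4\log|Y|$. Since $b$ is real, (5.4) gives

$$\frac d{d\theta}\log|Y|=\operatorname{Re}\big[iz\big((EY)^{-1}-EY\big)\big].$$

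By (4.4), $\hat b-b$ is a smooth function of $(\theta,a,Y)$. As $Y\in H^2$, the map $(a,b)\mapsto(\hat a-a,\hat b-b)$ is differentiable into $H^3\times H^2$. So the derivative of each transformation is the identity plus a compact operator on $\widetilde{\mathcal C}$. The derivative of the data of $w^{0,g}$ is $(g,\Lambda g)$, and (c) follows.

**(d)** Apply the upward transformations at $\kappa=0$ to $w^{0,tg}$, and call the results $U_t^j$. On any fixed annulus $\delta\le|z|\le r$ they are defined for small $t$ and depend smoothly on $t$. They and their functions $y$ are single-valued, being limits as $\kappa\downarrow0$ of functions defined on $\overline D$. Thus $v=\partial_tU_t^K|_{t=0}$ is harmonic in $D\setminus\{0\}$ and has Cauchy data $Lg$.

*Proof of (5.2).* We claim that $\partial_tU^j_t|_{t=0}=2\operatorname{Re}\varphi_j$, where $\varphi_j$ is meromorphic and its principal part $\varphi_j^-$ is an odd polynomial in $1/z$ of degree at most $2j-1$. For $j=0$ this means that $\varphi_0$ is holomorphic, which is clear.

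In the step from $j-1$ to $j$ we have $y=-y_j$ at $t=0$. Put $\chi=\partial_ty/y$ at $t=0$. Differentiating (4.5) gives

$$\varphi_j=2\chi-\varphi_{j-1},\qquad\chi'=\varphi_{j-1}'+(y_j+1/y_j)\chi.$$

By Lemma 4.2, the second equation is $(\rho\chi)'=\rho\varphi_{j-1}'$, where $\rho=z^{2j-1}e$ and $e$ is a unit of $\mathcal E_j$. Hence

$$\chi=\rho^{-1}\Big(\text{const}+\int_0^z\rho\,(\varphi^-_{j-1})'\Big)+\text{holomorphic}.$$

The bracket lies in $\mathcal E_j$, and elements of $z^{1-2j}\mathcal E_j$ have odd principal part. This proves the claim, and with it (5.2).

*Proof of (5.3).* On the annulus, $U_t^K$ is a $C^1$ limit of solutions on $\overline D$. As in Proposition 3.1, for every $\mu\ne0$ all holomorphic solutions ψ of the first system in (3.1), with $u=U_t^K$, are single-valued.

Fix the initial value of ψ and differentiate in $t$ at $t=0$. This gives $\det(\psi,\partial_t\psi)'=-v_z\psi_1\psi_2$. Therefore

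$$\oint v_z\psi_1\psi_2\,dz=0\tag{5.5}$$

for every solution at $t=0$ and every $\mu\ne0$.

Replacing $U$ by $-U$ exchanges $\psi_1$ and $\psi_2$, so assume $k_i>0$. Write $\psi=(f^{1/2}\zeta_1,f^{-1/2}\zeta_2)$. The system becomes $\zeta_1'=\mu\zeta_2/f$, $\zeta_2'=\mu f\zeta_1$. By (5.1), the pair

$$\Big(\sum_{j<K}\mu^{2j}X_{2j},\ \sum_{j<K}\mu^{2j+1}X_{2j+1}\Big)$$

solves it up to $O(\mu^{2K})$. On a fixed circle, the exact solution with the same initial value therefore satisfies

$$\psi_1\psi_2=\sum_{m<K}\mu^{2m+1}P_m+O(\mu^{2K}).$$

Substituting in (5.5) and comparing powers of μ gives (5.3). ∎

## 6. Proof of Theorem B

We use the following form of unique continuation.

**(UC)** Let $w\not\equiv0$ be harmonic in a connected open subset of Ω containing a collar of $\partial\Omega$, with $w=0$ on $\partial\Omega$. Then $\partial_\nu w\ne0$ on a dense open subset of $\partial\Omega$.

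Indeed, if $\partial_\nu w$ vanished on an arc, the extension of $w$ by zero across that arc would be harmonic.

Choose discs $D_i$ about the points $\xi_i$ as in Section 4, with disjoint closures contained in Ω. Put $\Omega'=\Omega\setminus\bigcup\overline{D_i}$. From now on Φ, $L$ and $\mathcal C$ denote the products over $i$.

Given smooth vector fields $V_1,\dots,V_d$ supported near $\partial\Omega$, put $\Omega^t=(\mathrm{id}+\sum t_lV_l)\Omega$. For small $(\kappa,\phi,t)$, with $\phi\in H^2(\bigcup\partial D_i)$, solve (4.1) in $\Omega^t\setminus\bigcup\overline{D_i}$ with boundary values $0$ on $\partial\Omega^t$ and $U+\phi$ on the circles. After pulling back to Ω′, the implicit function theorem gives a solution close to $U$ in $H^{5/2}$, depending smoothly on the parameters. Let $\Psi(\kappa,\phi,t)\in\mathcal C$ be its Cauchy data on the circles.

We solve

$$\Phi(\kappa,g)=\Psi(\kappa,\phi,t),\tag{6.1}$$

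which holds at the origin. For $\kappa>0$, a solution of (6.1) gives a $C^1$ weak solution of (1.1) in $\Omega^t$, hence a smooth solution. If $(g,\phi,t)\to0$ as $\kappa\to0$, these solutions converge to $U$, by Proposition 5.1(a) and Lemma 2.1.

At the origin, $\partial_\phi\Psi$ sends φ to the Cauchy data of its harmonic extension to Ω′ that vanishes on $\partial\Omega$. This is $(\phi,-\Lambda\phi)$ plus a smoothing operator. Hence

$$\mathcal L(g,\phi):=Lg-\partial_\phi\Psi\,\phi=\big(g-\phi,\ \Lambda(g+\phi)\big)+\text{compact}$$

is Fredholm of index zero.

**Part 2.** Let $(g,\phi)\in\ker\mathcal L$. The harmonic extension of φ and the functions from Proposition 5.1(d) have the same Cauchy data on the circles. They join to an element of $\mathcal V$ satisfying (5.3), which is zero by nondegeneracy. Thus $\phi=0$ and $Lg=0$, so $g=0$.

Therefore $\mathcal L$ is invertible. For small κ, equation (6.1) with $t=0$ has a unique small solution $(g,\phi)$. This defines $u_\lambda$.

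Suppose $u_n$ converges to $U$. Near the circles the convergence is smooth, so $\phi_n=(u_n-U)|_{\bigcup\partial D_i}\to0$ in $H^2$. In Ω′, $u_n$ coincides with the outer solution constructed above, by the Poincaré argument in the proof of Proposition 5.1(b). In the discs, Proposition 5.1(b) applies. Thus $u_n$ comes from a small solution of (6.1), and $u_n=u_{\lambda_n}$.

**Part 1.** The derivative of Ψ in the direction of a vector field $V$ is $(0,r\partial_rv_V)$. Here $v_V$ is harmonic in Ω′, vanishes on the circles, and equals $-(V\cdot\nu)\partial_\nu U$ on $\partial\Omega$.

Suppose $(\ell_0,\ell_1)\in H^{-2}\times H^{-1}$ annihilates all these vectors and the range of $\mathcal L$. Let $w$ be harmonic in Ω′, zero on $\partial\Omega$, with distributional boundary values $\ell_1$ on the circles. Green's formula gives

$$\int_{\partial\Omega}(V\cdot\nu)\,\partial_\nu U\,\partial_\nu w=0\quad\text{for all }V.$$

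By (UC), $w=0$, so $\ell_1=0$. Testing on $\mathcal L(0,\phi)$ then gives $\ell_0=0$.

The range of $\mathcal L$ is closed and has finite codimension. We can therefore choose $V_1,\dots,V_d$ so that the derivative of $\Phi-\Psi$ in $(g,\phi,t)$ is onto. The implicit function theorem gives solutions of (6.1) with $(g,\phi,t)=O(\kappa)$. ∎

## 7. Proof of Theorem C

**Part 1.** A domain that is symmetric about one of its points carries every order, by [GP].

Conversely, suppose Ω carries orders $k_n\to\infty$ at points $\xi_n$. By Theorem A,

$$\partial_z^{2j-1}H(z,\xi_n)\big|_{z=\xi_n}=0\qquad(j\le k_n).$$

In particular the $\xi_n$ are critical points of the Robin function. Such points stay away from $\partial\Omega$. Otherwise, rescaling by the distance to the boundary would produce a critical point for a half-plane, and there is none.

So a subsequence converges to a point of Ω, which we take to be $0$. All odd $z$-derivatives of $H(\cdot,0)$ vanish there. Hence $G(z,0)=G(-z,0)$ near $0$. By analyticity this holds on the component $\mathcal O$ of $\Omega\cap(-\Omega)$ containing $0$.

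A point $z\in\Omega\cap\partial\mathcal O$ would satisfy $-z\in\partial\Omega$, and so $G(z,0)=0$. This is impossible. Thus $\mathcal O=\Omega$, and $\Omega=-\Omega$.

**Part 2.** With $z=F(w)$ we have $U=8\pi kG(\cdot,0)=-4k\log|w|$. So $U$ is balanced exactly when $F^{-1}\in z\mathcal E_k$. This is equivalent to $F\in w\mathcal E_k$, which is (1.3). Necessity follows from Theorem A.

Assume (1.3). The classes $z^n\mathcal E_k$ and $w^n\mathcal E_k$ then coincide. We may therefore compute (5.1) in the variable $w$, again with zero constant terms:

$$dX_{2j+1}=w^{-2k}F'X_{2j}\,dw,\qquad dX_{2j+2}=w^{2k}F'X_{2j+1}\,dw.\tag{7.1}$$

Write $P_m=\sum_nP_{m,n}w^n$. The elements of $\mathcal V$ are $\operatorname{Re}\sum(c_nw^{-n}-\bar c_nw^n)$, summed over $n=1,3,\dots,2k-1$. Condition (5.3) becomes

$$\sum_{n=1,3,\dots,2k-1}n\,\big(P_{m,n}c_n+P_{m,-n}\bar c_n\big)=0,\qquad0\le m<k.\tag{7.2}$$

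Let $\mathcal D_k$ be the determinant of this real system. By (7.1), the coefficients $P_{m,\pm n}$ in (7.2) are polynomials in $a_3,\dots,a_{4k-1}$.

For $F(w)=w$, the $X_j$ are monomials. The coefficient of $X_{2j}$ has sign $(-1)^j$, and that of $X_{2j+1}$ has sign $(-1)^{j+1}$. All terms of $P_m$ thus have the same sign, so $P_m$ is a nonzero multiple of $w^{2m+1-2k}$. Hence $\mathcal D_k(0)\ne0$. Sufficiency follows from Theorem B(2).

**Part 3.** The Robin function of a bounded convex planar domain has exactly one critical point [CF]. So one-point blow-up can occur only at $0$, and $a_2=0$. By part 2, $a_4=0$ is necessary. Assuming it, we show that (7.2) has only the zero solution.

Write $F'=1+pw^2+qw^4+6a_6w^5+sw^6+\cdots$. After a rotation, $p\ge0$. From (7.1),

$$\begin{aligned}P_0=X_1&=-\tfrac13w^{-3}-pw^{-1}+qw+3a_6w^2+\tfrac s3w^3+\cdots,\\ X_2&=-\tfrac16w^2-\tfrac p3w^4+\big(\tfrac q9-\tfrac{p^2}6\big)w^6+\cdots,\\ X_3&=\tfrac16w^{-1}-\tfrac p2w-\big(\tfrac q{54}+\tfrac{p^2}6\big)w^3+\cdots,\\ P_1=X_3+X_1X_2&=\tfrac29\big(w^{-1}-pw+(p^2-q)w^3+\cdots\big).\end{aligned}$$

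Put $x_1=c_1$, $x_2=\sqrt3c_3$, $\sigma=\sqrt3(q-p^2)$ and $\tau=s-3p(q-p^2)$. Then (7.2) is equivalent to

$$\bar x_1=px_1+\sigma x_2,\qquad\bar x_2=\sigma x_1+\tau x_2.\tag{7.3}$$

By convexity, $1+wF''/F'$ has positive real part, and so does its even part. That even part can therefore be written as

$$\frac{1+t\omega(t)}{1-t\omega(t)},\qquad t=w^2,$$

with $\omega=\sum\omega_nt^n$ holomorphic and $|\omega|\le1$ on $\mathbb D$. Comparing coefficients gives

$$\omega_0=p,\qquad\sigma=\tfrac{\sqrt3}2\omega_1,\qquad\tau=p^3+\tfrac13(\omega_2-p\omega_1).$$

Since Ω is smooth, $F''/F'$ is bounded, so $p<1$. Put $\delta=1-p^2$. Two applications of the Schwarz lemma give

$$\omega_1=\delta\alpha,\qquad\omega_2=\delta\big((1-|\alpha|^2)\beta-p\alpha^2\big),\qquad|\alpha|,|\beta|\le1.$$

The first equation of (7.3) and its conjugate give $\delta x_1=p\sigma x_2+\bar\sigma\bar x_2$. The second then becomes

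$$\big(1-|\sigma|^2/\delta\big)\bar x_2=\big(\tau+p\sigma^2/\delta\big)x_2.$$

However,

$$\begin{aligned}\Big|\tau+\frac{p\sigma^2}\delta\Big|+\frac{|\sigma|^2}\delta&=\Big|p^3+\delta\Big(-\frac{p\alpha}3+\frac{5p\alpha^2}{12}+\frac{(1-|\alpha|^2)\beta}3\Big)\Big|+\frac34\delta|\alpha|^2\\&\le p^3+\frac34\delta(1+p)=1-\frac{(1-p)^3}4<1.\end{aligned}$$

Thus $x_2=0$, and then $x_1=0$.

**Part 4.** If $|a|<(2m+2)^{-2}$, then $|wF''/F'|<1$ on $\overline{\mathbb D}$, so $F$ maps conformally onto a smooth convex domain. Since $a_2=0$, the unique critical point of its Robin function is $0$.

Condition (1.3) holds exactly for $k\le m$. For these $k$ and small $a$, we have $\mathcal D_k\ne0$. Apply part 2. ∎

## 8. Proof of Theorem D

**Lemma 8.1.** *A balanced configuration with all $k_i=\pm1$ is nondegenerate if and only if ξ is a nondegenerate critical point of $\mathcal H_k$.*

*Proof.* Here $\mathcal V$ consists exactly of the derivatives $v$ of $U$ under displacements $\dot\xi$ of the points. Near $\xi_i$, the function $v+2\operatorname{Re}(\dot\xi_iU_z)$ is harmonic. Its $z$-derivative at $\xi_i$ is the variation of $\partial_zh_i(\xi_i)$.

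The function $P_0=X_1$ has a simple pole, and

$$\operatorname{Res}(U_{zz}X_1)=-\operatorname{Res}(U_zf)=\mp\operatorname{Res}f'=0.$$

So (5.3) says precisely that the variation of $\partial_zh_i(\xi_i)$ vanishes for each $i$. Since $\nabla_{\xi_i}\mathcal H_k=\frac{k_i}{4\pi}\nabla h_i(\xi_i)$, the lemma follows. ∎

**Part 1.** Fix $k=(k_1,\dots,k_N)$. For $\theta\in\Theta$ and distinct points $x_i\in\Omega_0$, let $U$ be the configuration in $\Omega=(\mathrm{id}+\theta)\Omega_0$ with $\xi_i=x_i+\theta(x_i)$. Define

$$\mathcal B(\theta,x)=\big(\partial_z^{2j-1}h_i(\xi_i)\big)_{i\le N,\ j\le|k_i|}\in\mathbb C^{\sum|k_i|}.$$

This map is smooth. We claim that $\partial_\theta\mathcal B$ is onto at every point.

Deform Ω by a vector field $V$ vanishing near $S$. The variation $\dot U$ is harmonic in Ω, with boundary values $-(V\cdot\nu)\partial_\nu U$. Suppose the functional $\operatorname{Re}\sum c_{ij}\partial_z^{2j-1}\dot U(\xi_i)$ vanishes for all such $V$. Poisson's formula gives

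$$\partial_\nu U\,\partial_\nu w=0\ \text{ on }\partial\Omega,\qquad w=\operatorname{Re}\sum c_{ij}\,\partial_\xi^{2j-1}G(\cdot,\xi)\big|_{\xi=\xi_i}.$$

By (UC), $w=0$. Inspecting its poles gives $c_{ij}=0$, which proves the claim.

Let $Q$ be a compact set of $N$-tuples of distinct points of $\Omega_0$. Consider the set of θ for which $\partial_x\mathcal B$ is onto at every zero of $\mathcal B(\theta,\cdot)$ in $Q$. This set is open.

It is also dense. Near any given θ, compactness provides a finite-dimensional family of deformations on which $\mathcal B$ is a submersion for $x$ near $Q$. The parametric transversality theorem then applies.

Intersect these sets over all $k$ and a countable exhaustion by sets $Q$. For θ in the resulting residual set, $\partial_x\mathcal B:\mathbb R^{2N}\to\mathbb R^{2\sum|k_i|}$ is onto at every balanced configuration. This forces all $|k_i|=1$, and Theorem A gives part 1. By Lemma 8.1, every balanced configuration is also nondegenerate.

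**Part 2.** Suppose there are infinitely many distinct balanced configurations $U_n$ with the same $N$. By Theorem B(2), choose solutions $u_n$, with $\lambda_n\to0$, whose two mass measures are within $1/n$ of those of $U_n$ in a metric for weak convergence on $\overline\Omega$.

By Theorem A, a subsequence converges to a balanced configuration $U$, all of whose points are simple. The points of $U_n$ then converge to those of $U$, one to one and with matching signs. This contradicts the fact that a nondegenerate critical point is isolated. Finiteness follows.

For small λ, the corresponding solutions $u_\lambda$ are distinct and have mass less than $M$. Suppose there were other nonzero solutions of mass at most $M$ along a sequence $\lambda_n\to0$. A subsequence would converge to a balanced configuration $U$ with $N<M/8\pi$.

If $U\ne0$, this contradicts the uniqueness in Theorem B(2). If $U=0$, the solutions are uniformly bounded and satisfy $|\Delta u_n|\le C\lambda_n|u_n|$. They then vanish for large $n$, again a contradiction. ∎
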